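\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\mm}{\mathfrak m}
\newcommand{\qq}{\mathfrak q}
\newcommand{\R}{\mathbb R}
\renewcommand{\d}{\mathrm d}
\newcommand{\D}{\mathrm D}
\newcommand{\E}{\mathcal E}
\newcommand{\U}{\mathcal U}
\newcommand{\ms}{(X,\d,\mm)}
\newcommand{\CD}{\mathrm{CD}}
\newcommand{\RCD}{\mathrm{RCD}}
\DeclareMathOperator{\Per}{Per}

\title{Concave isoperimetric profiles and rigidity in metric measure spaces
with non-negative Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
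\maketitle

\begin{abstract}
We prove that the isoperimetric profile of every $\CD(0,\infty)$ space is concave. This adds a remainder term to Han's isoperimetric inequality involving volume entropy. We also characterize the equality cases of that inequality without the Riemannian assumption. The method gives the sharp inequality $-II''\ge K+(I')^2/(N-1)$ for the profile of every $\CD(K,N)$ space, with $K\in\R$ and $1<N\le\infty$, wherever the profile is positive. This proves a conjecture of Antonelli--Pasqualetto--Pozzetta--Semola, and yields the L\'evy--Gromov and Bakry--Ledoux inequalities with no non-branching assumption.
\end{abstract}

\section{Introduction}

In this paper we determine the \emph{shape of the isoperimetric profile} of a metric measure space with non-negative Ricci curvature in the sense of Lott--Sturm--Villani, and the \emph{equality cases} of its dimension-free isoperimetric inequality.

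Throughout, $(X,\d)$ is complete, separable and not a point, and $\mm$ is a Borel measure with full support which is finite on bounded sets. For a Borel set $E$ put $E^r:=\{\d(\cdot,E)<r\}$. Its \emph{Minkowski content} and \emph{perimeter} are
\[
\mm^+(E):=\liminf_{r\downarrow0}\frac{\mm(E^r\setminus E)}r,\qquad
\Per(E):=\inf\,\liminf_{n\to\infty}\int\operatorname{lip}(f_n)\,\d\mm .
\]
The infimum is over sequences of Lipschitz functions with $\|f_n-\chi_E\|_{L^1}\to0$. The perimeter is $L^1$-lower semicontinuous, is invariant under complementation, and satisfies $\Per\le\mm^+$ (see \cite{ADG}). The \emph{isoperimetric profile} is
\[
I(v):=\inf\{\Per(E):\mm(E)=v\},\qquad 0<v<\mm(X).
\]

\begin{definition}[Lott--Sturm--Villani \cite{LV,S1,S2}, in Sturm's form]\label{def:cd}
The space satisfies $\CD(K,\infty)$ if any two probability measures $\mu_i=\rho_i\mm$, $i=0,1$, with bounded densities and supports admit an optimal plan $\pi$ for the cost $\d^2$ and a $W_2$-geodesic $\mu_t=\rho_t\mm$ such that
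\begin{equation}\label{eq:cdinf}
\int\rho_t\ln\rho_t\,\d\mm\le(1-t)\int\rho_0\ln\rho_0\,\d\mm+t\int\rho_1\ln\rho_1\,\d\mm-\frac K2t(1-t)\int\d^2\,\d\pi .
\end{equation}
For $1<N<\infty$, the condition $\CD(K,N)$ requires instead that, for all $N'\ge N$,
\begin{equation}\label{eq:cdn}
\int\rho_t^{1-1/N'}\d\mm\ge\int\Big(\tau^{(1-t)}_{K,N'}(\d(x,y))\rho_0(x)^{-1/N'}+\tau^{(t)}_{K,N'}(\d(x,y))\rho_1(y)^{-1/N'}\Big)\d\pi .
\end{equation}
Here $\tau^{(t)}_{K,N}(r)=t^{1/N}(\mathrm{sn}(tr)/\mathrm{sn}(r))^{1-1/N}$ if $Kr^2<(N-1)\pi^2$, and it is $+\infty$ otherwise. The function $\mathrm{sn}$ solves $(N-1)y''+Ky=0$, $y(0)=0$, $y'(0)=1$.
\end{definition}

Letting $N'\to\infty$ shows that a geodesic satisfying \eqref{eq:cdn} also satisfies \eqref{eq:cdinf}. All these spaces are length spaces \cite{S1,S2}.

Han \cite{Han} proved that in a $\CD(0,\infty)$ space the \emph{volume entropy} $h:=\lim_{r\to\infty}r^{-1}\ln\mm(B_r(x_0))$ exists, and that
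\begin{equation}\label{eq:han}
\mm^+(\Omega)\ge\Per(\Omega)\ge h\,\mm(\Omega)\qquad\text{whenever }\mm(\Omega)<\infty,
\end{equation}
where $h$ cannot be replaced by a larger constant. In particular $h<\infty$. This is the dimension-free counterpart of an inequality of Balogh--Krist\'aly \cite{BK}. It was extended to irreversible Finsler manifolds by Cheng--Feng--Liu \cite{CFL}.

Inequality \eqref{eq:han} identifies the best linear function below $I$. Our first result describes $I$ itself.

\begin{theorem}[Sharp isoperimetric inequality]\label{th:conc}
The profile of a $\CD(0,\infty)$ space is finite and concave. If $\mm(X)=\infty$, then $I(v)-hv$ is non-negative, non-decreasing and $o(v)$ at infinity. Moreover, for all $v>0$ and all $\Omega$ of finite measure,
\begin{equation}\label{eq:main}
\Per(\Omega)\ge h\,\mm(\Omega)+\big(I(v)-hv\big)\min\Big\{1,\frac{\mm(\Omega)}v\Big\}.
\end{equation}
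In particular, if $I(v)=hv$ for one volume, attained or not, then this holds for all volumes.

Conversely, every positive concave function on $(0,\infty)$ is the profile of a $\CD(0,\infty)$ space.
\end{theorem}

On weighted manifolds, concavity is classically derived from the existence and regularity of isoperimetric regions; see Bavard--Pansu \cite{BP}, Bayle \cite{Bayle} and E.~Milman \cite{Mil}. The closest non-smooth result is due to Antonelli--Pasqualetto--Pozzetta--Semola \cite{APPS}. They proved \eqref{eq:ode} below for $\RCD(K,N)$ spaces with $\mm=\mathcal H^N$ and a uniform lower bound on the volume of unit balls. In their introduction they conjecture it for $\RCD(K,\infty)$ spaces, and ask whether it holds for $\CD(K,N)$ spaces, possibly assuming essential non-branching. The next theorem answers both.

\begin{theorem}[Sharp differential inequality]\label{th:ode}
Let $\ms$ be a $\CD(K,N)$ space with $K\in\R$ and $1<N\le\infty$. If $\psi$ is $C^2$, $\psi\le I$ near $v$ and $\psi(v)=I(v)>0$, then
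\begin{equation}\label{eq:ode}
-\psi(v)\psi''(v)\ge K+\frac{\psi'(v)^2}{N-1}.
\end{equation}
If $N=\infty$ or $K\ge0$, the condition $I(v)>0$ can be dropped.
\end{theorem}

For $K>0$, let $I_{K,N}$ be the profile of half lines for the probability density proportional to $\mathrm{sn}^{N-1}$ on $[0,\pi\sqrt{(N-1)/K}]$, or to $e^{-Kx^2/2}$ on $\R$ if $N=\infty$.

\begin{corollary}[L\'evy--Gromov and Bakry--Ledoux inequalities]\label{cor:lg}
If $\ms$ is a $\CD(K,N)$ space with $K>0$, $1<N\le\infty$ and $\mm(X)=1$, then $I\ge I_{K,N}$.
\end{corollary}

For $N<\infty$, Cavalletti--Mondino \cite{CM} proved this in essentially non-branching spaces. For $N=\infty$, the inequality of Bakry--Ledoux \cite{BL} was extended to $\RCD(K,\infty)$ spaces by Ambrosio--Mondino \cite{AM} and to Finsler manifolds by Ohta \cite{Ohta}.

We turn to equality in \eqref{eq:han}. Han \cite{Han} showed that if $X$ is $\RCD(0,\infty)$ and $h>0$, equality forces an isometric splitting $X\cong(\R,e^{ht}\d t)\times Y$ in which $\Omega$ is a half space. This conclusion is false under $\CD(0,\infty)$ alone (Remark \ref{rk:ex}). The next theorem gives the exact replacement. For a $1$-Lipschitz function $\phi$, a \emph{$\phi$-line} is an isometric embedding $\gamma:\R\to X$ with $\phi(\gamma_t)=t$ for all $t$.

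\begin{theorem}[Rigidity theorem]\label{th:rigid}
Let $\ms$ be a $\CD(0,\infty)$ space with $h>0$, and let $0<\mm(\Omega)<\infty$. The following are equivalent.
\begin{itemize}
\item[(i)] $\Per(\Omega)=h\,\mm(\Omega)$.
\item[(ii)] Up to a null set, $\Omega=\{\phi<0\}$ for a $1$-Lipschitz function $\phi$ such that $\mm(\{\phi<t\})=e^{ht}\mm(\Omega)$ for all $t\in\R$.
\item[(iii)] Up to a null set, $\Omega=\{\phi<0\}$ for a $1$-Lipschitz function $\phi$, and there is a finite measure $\qq$ on the $\phi$-lines such that
$\mm=\int\gamma_\sharp(e^{ht}\d t)\,\d\qq(\gamma)$.
\end{itemize}
If these conditions hold and $X$ is proper and non-branching, then there is a homeomorphism $X\cong\R\times Y$ which carries $\phi$ to the first coordinate and $\mm$ to $e^{ht}\d t\times\mm_Y$, with $\mm_Y$ finite.
\end{theorem}

All the proofs rest on one construction, Proposition \ref{prop:step}. Given nested sets $A\subset B$, it shrinks $A$ and enlarges $B$ so that their boundaries move apart, while controlling a weighted sum of their perimeters. It needs no isoperimetric regions and no needle decomposition.

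Several ingredients have precedents. Sliding arguments combined with the Hopf--Lax formula are used in $\RCD$ spaces by Mondino--Semola \cite{MS} and in \cite{APPS}. De Philippis--M\'esz\'aros--Santambrogio--Velichkov \cite{DMSV} found that certain projections in Euclidean optimal transport decrease the total variation. Our diffuse perimeter is of Modica--Mortola type \cite{MM}. Our first variation argument adapts those of Ambrosio--Gigli--Savar\'e \cite{AGS} for the derivative of the entropy and the metric Brenier theorem.

Section \ref{sect:main} contains the construction and the proofs of the inequalities. Section \ref{sect:rigid} treats stability and rigidity.

\section{Sharp Isoperimetric Inequalities}\label{sect:main}

For a Lipschitz function $u$, we write $|\D u|$ for the \emph{ascending slope}
\[
|\D u|(x):=\limsup_{y\to x}\frac{(u(y)-u(x))_+}{\d(x,y)}.
\]
It is a bounded Borel upper gradient of $u$. If $\tilde u\le u$, then $|\D\tilde u|\le|\D u|$ on $\{\tilde u=u\}$.

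While it is finite, the monotone function $t\mapsto\mm(E^t)$ has derivative at least $\mm^+(E^t)$ wherever the derivative exists. Hence
\begin{equation}\label{eq:growth}
\mm(E^r)\ge\mm(E)+\int_0^r\mm^+(E^t)\,\d t,\qquad\text{and under }\CD(0,\infty),\quad\mm(E^r)\ge e^{hr}\mm(E).
\end{equation}
The second inequality uses \eqref{eq:han}. We also need the following variant of the relaxation results in \cite{ADG}.

\begin{lemma}\label{lem:approx}
{\rm(a)} If $f:X\to[0,1]$ is Lipschitz and constant outside a bounded set, then
\[
\int_0^1\mm^+(\{f>t\})\,\d t\le\int|\D f|\,\d\mm.
\]

{\rm(b)} Let $E$ have positive measure and finite perimeter, and let $\eta>0$. Assume that $\mm(E)<\infty$ (respectively, that $X\setminus E$ is bounded). Then there is a non-empty $F\subset E^\eta$, bounded (respectively, with bounded complement), with the following property. For a set of $t\in(0,\eta)$ of positive measure, $\mm(F^t\triangle E)<\eta$, and $s\mapsto\mm(F^s\setminus F)$ has a derivative at $t$ which is less than $\Per(E)+\eta$.
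\end{lemma}

\begin{proof}
(a) We have $\int_0^1\mm(\{f>t\}^r\setminus\{f>t\})\,\d t=\int(\sup_{B_r(x)}f-f(x))\,\d\mm(x)$. Divide by $r$, and use Fatou's lemma on the left and its dominated reverse form on the right.

(b) Take $f_n:X\to[0,1]$ realizing $\Per(E)$. Using Lipschitz cut-offs, we may assume that $f_n=0$ outside $E^\eta$, and that $f_n=0$ (respectively, $1$) outside a bounded set. Indeed, a cut-off costs at most a constant times the integral of $f_n$ (or of $1-f_n$) over its transition region, and this can be made arbitrarily small.

By (a), for large $n$ some superlevel set $F$ of $f_n$ satisfies $\mm(F\triangle E)<\min\{\eta,\mm(E)\}$ and $\mm^+(F)<\Per(E)+\eta$. Choose a small $s$ with $\mm(F^s\setminus F)<s(\Per(E)+\eta)$. The claim follows, since the integral of the derivative of a non-decreasing function is at most its increment.
\end{proof}

If $\mm(E)<\infty$ and $t<t'$ are two values as in (b), we call $A=F^t$, $B=F^{t'}$ an \emph{$\eta$-pair for $E$}. Both sets are bounded, are $\eta$-close to $E$ in measure, and have perimeter less than $\Per(E)+\eta$. Moreover $A^{t'-t}\subset B$.

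\subsection{Moving two boundaries apart}

For $N<\infty$ define
\begin{equation}\label{eq:ab}
\begin{aligned}
\alpha(r)&:=N\,\partial_t\tau^{(t)}_{K,N}(r)\big|_{t=1}-1=N-1-\tfrac13Kr^2+O(r^4),\\
\beta(r)&:=N\,\partial_t\tau^{(t)}_{K,N}(r)\big|_{t=0}=N+\tfrac16Kr^2+O(r^4).
\end{aligned}
\end{equation}

\begin{proposition}\label{prop:step}
Let $\ms$ be a $\CD(K,N)$ space. Fix $\theta,\Lambda>0$ and $0<r_-<r_+$ with $Kr_+^2<N-1$. Fix a Lipschitz function $\psi:[0,\infty)\to[0,\infty)$ such that
\[
\mathcal D(E):=\Per(E)-\psi(\mm(E))\ge0\qquad\text{for all bounded }E.
\]
There are $C,\sigma_0>0$, depending only on these data, with the following property.

Let $0<\sigma<\sigma_0$, $r\in[r_-,r_+]$ and $j\in[\frac12,2]$. Let $A,B$ be bounded sets of perimeter at most $\Lambda$, with $A^r\subset B$, $\mm(A)>0$ and $\mm(X\setminus B)>0$. Put $Z:=\mathcal D(A)+\theta\mathcal D(B)$. Then there are bounded sets $A',B'$ with $(A')^{r+\sigma}\subset B'$, and numbers $a,b\ge0$, such that the following relations hold up to errors of at most $C\sigma^2$. We write $\Delta_A:=\Per(A')-\Per(A)$ and $\Delta_B:=\Per(B')-\Per(B)$.
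\begin{itemize}
\item[(i)] $\mm(A'\setminus A)=\mm(B\setminus B')=0$, \ $\mm(A\setminus A')=a$, \ $\mm(B'\setminus B)=b$.
\item[(ii)] $a\le\sigma\big(\psi(\mm(A))+Z\big)$ and $b\le\sigma\big(\psi(\mm(B))+Z/\theta\big)$.
\item[(iii)] If $N=\infty$, then $a=\theta b$ and $\Delta_A+\theta\Delta_B\le-Kra$.
\item[(iv)] If $N<\infty$, then
\[
r\Delta_A\le(\alpha(r)+j)\,a-\beta(r)\,\theta b,\qquad
r\theta\Delta_B\le(\alpha(r)+1/j)\,\theta b-\beta(r)\,a .
\]
\end{itemize}
\end{proposition}

We replace $A$ and $X\setminus B$ by functions with thin transition layers, and express their separation as a Kantorovich constraint for the quadratic cost. We tighten the constraint in small steps, projecting onto it each time. The projected functions are Kantorovich potentials between the two removed layers, so the curvature-dimension condition applies to them.

\begin{proof}
The proof has five steps. If $N=\infty$, we take $j=1$ and read $N/(N-1)$ as $1$. The letter $C$ denotes constants depending only on the data in the statement.

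\medskip
{\bf Step 1.} Diffuse interfaces.

Choose an even $\omega\in C^1(\R)$ which is positive on $(-\frac12,\frac12)$, zero elsewhere and non-increasing on $[0,\infty)$, with $\int\omega=1$ and $\omega(0)\le1+\sigma$. For $\epsilon>0$ and $i=0,1$ put
\[
(A_0,A_1):=(A,X\setminus B),\quad(\theta_0,\theta_1):=(1,\theta),\quad(\epsilon_0,\epsilon_1):=(\epsilon,j\epsilon),\quad j_i:=\epsilon_{1-i}/\epsilon_i,
\]
\[
T_i(t):=\int_{-\infty}^{t/\epsilon_i}\omega,\qquad
e_i(u):=\tfrac12T_i'(u)\big(1+|\D u|^2\big),\qquad
\E_i(u):=\int e_i(u)\,\d\mm .
\]
Let $u$ be Lipschitz, with $T_i(u)$ identically $0$ or identically $1$ outside a bounded set. Then there is $t$ with $|t|\le(1-\sigma^2)\epsilon_i/2$ such that
\begin{equation}\label{eq:level}
\Per(\{u>t\})\le(1+C\sigma^2)\E_i(u),\qquad
\|T_i(u)-\chi_{\{u>t\}}\|_{L^1}\le C_{\omega,\sigma}\,\epsilon\,\E_i(u).
\end{equation}
Indeed, Lemma \ref{lem:approx}(a) gives $\int T_i'(t)\mm^+(\{u>t\})\,\d t\le\int T_i'(u)|\D u|\,\d\mm\le\E_i(u)$, and the excluded levels have $T_i'$-mass at most $2\sigma^2$. For the second bound, monotonicity of $\omega$ gives $\min\{T_i,1-T_i\}\le\epsilon_iT_i'$. Also, $\epsilon_iT_i'$ is bounded below on the permitted range of levels, independently of $\epsilon$.

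Apply Lemma \ref{lem:approx}(b) to $A_i$ with $\eta=\sigma^2/4$. We obtain $F_i$ and $t_i$, and set $u_i^0:=t_i-\d(\cdot,F_i)$. These functions are $1$-Lipschitz, so $\E_i(u_i^0)\le\int T_i'(u_i^0)\,\d\mm$. The kernel $T_i'$ is an average of uniform densities on centred intervals. Hence, as $\epsilon\to0$, the last integral tends to the derivative of $\mm(F_i^s\setminus F_i)$ at $s=t_i$. We fix $\epsilon$ so small that $4\epsilon<t_1$, $C_{\omega,\sigma}\epsilon\le\sigma^2$ and
\begin{equation}\label{eq:init}
\E_i(u_i^0)\le\Per(A_i)+\sigma^2,\qquad\|T_i(u_i^0)-\chi_{A_i}\|_{L^1}\le\sigma^2 .
\end{equation}

Let $n$ be large, $\delta:=(\sigma+2\sigma^2)/n$, and $r_k:=r-\sigma^2+k\delta$ for $0\le k\le n$. Constants in $O(\delta)$ and $O(\delta^2)$ may depend on everything except $n$ and $k$. We choose $n$ last. Put
\[
c_k(x,y):=\frac{\d(x,y)^2-r_k^2}{2r_k}\ \ge\ \d(x,y)-r_k,\qquad(u\oplus w)(x,y):=u(x)+w(y).
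\]
Since $\d(F_0,F_1)\ge r-2\eta$, we have $u_0^0\oplus u_1^0\le\d-r_0\le\min\{c_0,\d\}$. Fix a ball $\mathcal B$ outside which $u_0^0\le-r_n-t_1$ and $u_1^0=t_1$.

\medskip
{\bf Step 2.} Projection.

We construct $3$-Lipschitz functions $u_i^k\le u_i^{k-1}$ with $u_0^k\oplus u_1^k\le c_k$ and with $u_1^k=t_1$ outside $\mathcal B$. Suppose that $u_i:=u_i^{k-1}$ are given. With $s:=\d/r_k$ we have
\begin{equation}\label{eq:cdiff}
c_{k-1}-c_k=\frac\delta2\Big(1+\frac{r_k}{r_{k-1}}s^2\Big).
\end{equation}
This is at most $10\delta$ where $s\le3$, while $\d\le c_k$ where $s\ge3$. Since $u_0\oplus u_1\le\min\{c_{k-1},\d\}$, it follows that $u_0\oplus u_1\le c_k+10\delta$.

Among continuous pairs with $w_0\oplus w_1\le c_k$, we minimize
\[
\mathcal G(w_0,w_1):=\sum_{i=0,1}\int_X\int_{w_i(x)}^\infty\Big(\theta_i\big(T_i(u_i(x))-T_i(t)\big)_+\Big)^{\frac N{N-1}}\d t\,\d\mm(x).
\]
The following replacements preserve the constraint and do not increase $\mathcal G$. First replace $w_i$ by $(w_i\wedge u_i)\vee(u_i-10\delta)$. Then $w_0\oplus w_1\le\hat c:=\min\{c_k,\d\}$, and $\hat c$ is $3$-Lipschitz in each variable. Next increase $w_0$ to $u_0\wedge\inf_y(\hat c(\cdot,y)-w_1(y))$, and then increase $w_1$ in the same way.

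The resulting functions are $3$-Lipschitz. Also $w_1(y)=t_1$ for $y\notin\mathcal B$, because for such $y$ we have $u_0^0(x)+t_1\le\d(x,y)-r_n\le\hat c(x,y)$. By separability, a minimizing sequence of such pairs has a pointwise convergent subsequence. By Fatou's lemma its limit $(\tilde u_0,\tilde u_1)$ is a minimizer. We set $u_i^k:=\tilde u_i$, and note that $u_i-10\delta\le\tilde u_i\le u_i$.

Define
\[
p_i:=\theta_i\big(T_i(u_i)-T_i(\tilde u_i)\big),\qquad\rho_i:=p_i^{N/(N-1)},\qquad\mu_i:=\rho_i\mm .
\]
The functions $p_i$ are Lipschitz and non-negative, and they vanish outside $\mathcal B$. Consider the variations $(\tilde u_0+t,\tilde u_1-t)$ and $(1-t)\tilde u_i+tw_i$, where $(w_0,w_1)$ is any bounded continuous pair with $w_0\oplus w_1\le c_k$. For small $t$ the integrand of $\mathcal G$ still vanishes outside $\mathcal B$, so we may differentiate under the integral. We obtain
\[
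\mu_0(X)=\mu_1(X),\qquad\sum_i\int w_i\,\d\mu_i\le\sum_i\int\tilde u_i\,\d\mu_i .
\]
By Kantorovich duality \cite[Theorem 5.10]{V}, the supremum of $\sum_i\int w_i\,\d\mu_i$ is the optimal transport cost for $c_k$. Hence every $\d^2$-optimal plan from $\mu_0$ to $\mu_1$ is concentrated on pairs $(x,y)$ with
\begin{equation}\label{eq:contact}
\tilde u_0(x)+\tilde u_1(y)=c_k(x,y),\qquad p_0(x)>0,\qquad p_1(y)>0 .
\end{equation}
Where $p_i>0$ we have $|\tilde u_i|\le\epsilon_i/2+10\delta$. Consequently these pairs satisfy $|c_k(x,y)|\le2\epsilon$ and $|\d(x,y)-r|\le C\sigma$.

\medskip
{\bf Step 3.} First variation.

Suppose that $\mu_0\ne0$. Let $(\mu_t)$ and $\pi$ be given by Definition \ref{def:cd}; its inequalities remain valid when $\mu_t$ and $\pi$ are multiplied by a constant. By the superposition theorem \cite{Lis}, there is a measure $\Pi$ on geodesics whose time-$t$ marginal is $\mu_t$ and whose endpoint plan is optimal. Let $\U(\rho\mm):=-N\int\rho^{1-1/N}\d\mm$, or $\int\rho\ln\rho\,\d\mm$ if $N=\infty$. Put
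\[
S_i:=\limsup_{t\downarrow0}\frac{\U(\mu_{|i-t|})-\U(\mu_i)}t,\qquad
W_i(t):=\int_{-\infty}^t\Big(-zT_i''(z)-\frac{\epsilon_{1-i}}2|T_i''(z)|\Big)\d z .
\]
If $\mu_0=0$, put $S_i:=0$. We claim that
\begin{gather}
S_i\ge\theta_i\Big[r_k\big(\E_i(\tilde u_i)-\E_i(u_i)\big)+\int\big(W_i(u_i)-W_i(\tilde u_i)\big)\d\mm\Big]-O(\delta^2),\label{eq:first}\\
\|p_i\|_{L^1}\le\theta_i\,\delta\,\E_i(\tilde u_i)+O(\delta^2).\label{eq:speed}
\end{gather}
The argument is the same for both indices. We take $i=0$ and drop this index from the functions.

On $\{p=0\}$, either $\tilde u=u$, or $T'$ vanishes on $[\tilde u,u]$. In both cases $e(\tilde u)\le e(u)$ and $W(\tilde u)=W(u)$. So it suffices to prove the claims with all integrals restricted to $\{p>0\}$. This also covers the case $\mu_0=0$.

Let $\gamma$ be a geodesic whose endpoints satisfy \eqref{eq:contact}, and let $s:=\d(\gamma_0,\gamma_1)/r_k>0$. For every $x$ we have $\tilde u(x)-\tilde u(\gamma_0)\le c_k(x,\gamma_1)-c_k(\gamma_0,\gamma_1)$. Therefore
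\begin{equation}\label{eq:pot}
|\D\tilde u|(\gamma_0)\le s,\qquad\tilde u(\gamma_t)-\tilde u(\gamma_0)\le-(t-t^2/2)\,r_ks^2 .
\end{equation}
The measures $\mu_t$ are supported in a common bounded set, and their densities are uniformly integrable by \eqref{eq:cdinf}. By Lusin's theorem, $g(\gamma_t)\to g(\gamma_0)$ in $L^1(\Pi)$ for every bounded Borel function $g$. We apply this to the upper gradients $|\D u|$ and $|\D\tilde u|$. Along a sequence $t\downarrow0$, fixed from now on, we get for $\Pi$-a.e.\ $\gamma$
\[
\limsup\frac{|f(\gamma_t)-f(\gamma_0)|}t\le r_ks\,|\D f|(\gamma_0),\qquad f=u,\tilde u .
\]
Together with \eqref{eq:pot}, this gives $|\D\tilde u|(\gamma_0)=s$. By \eqref{eq:contact} we have $(u-\tilde u)(\gamma_0)\le(c_{k-1}-c_k)(\gamma_0,\gamma_1)$. So \eqref{eq:cdiff} gives $u-\tilde u\le\frac\delta2(1+|\D\tilde u|^2)+O(\delta^2)$ almost everywhere on $\{p>0\}$. This proves \eqref{eq:speed}.

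Evaluating all functions at $\gamma_0$, we also obtain
\begin{equation}\label{eq:pointwise}
\begin{aligned}
\liminf\frac{p(\gamma_t)-p(\gamma_0)}{\theta_0t}
&\ge r_ks\big(T'(\tilde u)s-T'(u)|\D u|\big)\\
&\ge r_k\big(e(\tilde u)-e(u)\big)+c_k(\gamma_0,\gamma_1)\big(T'(\tilde u)-T'(u)\big)\\
&\ge r_k\big(e(\tilde u)-e(u)\big)+W(u)-W(\tilde u)-O(\delta^2).
\end{aligned}
\end{equation}
The second line uses $2s|\D u|\le s^2+|\D u|^2$ and $c_k=r_k(s^2-1)/2$. For the third, write $T'(\tilde u)-T'(u)=-\int_{\tilde u}^uT''(z)\,\d z$. By \eqref{eq:contact}, $|c_k(\gamma_0,\gamma_1)-z|\le\epsilon_1/2+20\delta$ on this interval, whose length is at most $10\delta$.

It remains to relate \eqref{eq:pointwise} to $S_0$. Let $L(q):=-(N-1)q^{-1/(N-1)}$, or $L(q):=1+\ln q$ if $N=\infty$. Then $L$ is increasing and concave, with $L'(q)=q^{-N/(N-1)}$. By Young's inequality, the integrand of $\U(\rho\mm)$ is at least $\rho L(q)-q$ for all $q>0$, with equality when $q=\rho^{1-1/N}$. Fix $\zeta\in(0,1)$, and take $q=p+\zeta t$ on a ball $\mathcal B'$ containing all the geodesics. This gives
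\[
\frac{\U(\mu_t)-\U(\mu_0)}t\ge\int\frac{L(p(\gamma_t)+\zeta t)-L(p(\gamma_0))}t\,\d\Pi-\zeta\,\mm(\mathcal B').
\]
There is a constant $\ell\ge1$ with $p(\gamma_t)\ge p(\gamma_0)-\ell t$. It follows that $p(\gamma_t)+\zeta t\ge(\zeta/\ell)p(\gamma_0)$. By concavity of $L$, the integrand is therefore at least $-\ell(\ell/\zeta)^{N/(N-1)}/\rho_0(\gamma_0)$. This bound is integrable, since $\int\rho_0(\gamma_0)^{-1}\d\Pi=\mm(\{p>0\})<\infty$. Fatou's lemma, followed by $\zeta\to0$, yields
\[
S_0\ge\int\frac1{\rho_0(\gamma_0)}\liminf\frac{p(\gamma_t)-p(\gamma_0)}t\,\d\Pi .
\]
Inserting \eqref{eq:pointwise} proves \eqref{eq:first}.

\medskip
{\bf Step 4.} Summation.

We differentiate \eqref{eq:cdn} or \eqref{eq:cdinf} at both endpoints, and use $|\d-r|\le C\sigma$ $\pi$-almost everywhere. Up to an error $C\sigma(\|p_0\|_{L^1}+\|p_1\|_{L^1})$, we find
\begin{equation}\label{eq:upper}
\begin{aligned}
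S_i&\le(1+\alpha(r))\|p_i\|_{L^1}-\beta(r)\|p_{1-i}\|_{L^1}&&\text{if }N<\infty,\\
S_0+S_1&\le-Kr^2\|p_0\|_{L^1}&&\text{if }N=\infty.
\end{aligned}
\end{equation}
The terms containing $W_i$ in \eqref{eq:first} telescope. To evaluate their sum, note that
\begin{equation}\label{eq:W}
W_i(\infty)=1-j_i\omega(0)\ge1-j_i-2\sigma,\qquad|W_i-W_i(\infty)T_i|\le C\epsilon T_i' .
\end{equation}
On $(-\infty,0]$, the last bound follows from $|W_i'|\le C\epsilon T_i''$ and $T_i\le\epsilon_iT_i'$. On $[0,\infty)$ it follows by symmetry, since $W_i'$ and $T_i'$ are even.

Put
\[
G_i^k:=\E_i(u_i^k)-\E_i(u_i^0),\quad
a_i^k:=\int\big(T_i(u_i^0)-T_i(u_i^k)\big)\d\mm,\quad
M:=1+\max_{i,k}\E_i(u_i^k).
\]
By \eqref{eq:speed} we have $0\le a_i^k\le C\sigma M$. Suppose that $N<\infty$. Sum \eqref{eq:first} and \eqref{eq:upper} over $k\le l$, and use \eqref{eq:W} and summation by parts. For $n$ large this gives
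\begin{equation}\label{eq:sum}
\theta_i\Big(r_lG_i^l-\delta\sum_{k<l}G_i^k\Big)\le(\alpha(r)+j_i)\,\theta_ia_i^l-\beta(r)\,\theta_{1-i}a_{1-i}^l+C\sigma^2M .
\end{equation}
If $N=\infty$, then $\mu_0(X)=\mu_1(X)$ gives $a_0^l=\theta a_1^l$. In the same way, $G^k:=G_0^k+\theta G_1^k$ satisfies
\begin{equation}\label{eq:suminf}
r_lG^l-\delta\sum_{k<l}G^k\le-Kr^2a_0^l+C\sigma^2M .
\end{equation}

Choose $l$ maximizing $G_i^l$, or $G^l$ if $N=\infty$. Since $r_l-l\delta=r_0\ge r_-/2$, this maximum is at most $C\sigma M$. The energies are non-negative, so $M\le C+C\sigma M$. Thus $M\le C$ if $\sigma_0$ is small, and the maximum is at most $C\sigma$. In both cases, for all $k$,
\begin{equation}\label{eq:apriori}
\E_0(u_0^k)+\theta\E_1(u_1^k)\le\Per(A)+\theta\Per(B)+C\sigma .
\end{equation}
Moreover, the terms $\delta\sum_{k<l}$ in \eqref{eq:sum} and \eqref{eq:suminf} are at most $C\sigma^2$.

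\medskip
{\bf Step 5.} Return to sets.

Let $A'$ and $X\setminus B'$ be the superlevel sets of $u_0^n$ and $u_1^n$ given by \eqref{eq:level}. Put $a:=a_0^n$ and $b:=a_1^n$. Both $A'$ and $B'$ lie in $\mathcal B$. If $x\in A'$ and $y\notin B'$, then $c_n(x,y)\ge-2\epsilon$, and so $\d(x,y)\ge r_n-4\epsilon\ge r+\sigma$.

Property (i) follows from \eqref{eq:level}, \eqref{eq:init} and $u_i^n\le u_i^0$. The same estimates give $\Delta_A\le G_0^n+C\sigma^2$ and $\Delta_B\le G_1^n+C\sigma^2$. Now (iii) and (iv) follow by taking $l=n$ in \eqref{eq:suminf} and \eqref{eq:sum} and multiplying by $r/r_n$, since $a,b\le C\sigma$.

Finally, apply $\mathcal D\ge0$ to the level sets of $u_i^k$ given by \eqref{eq:level}, taking complements when $i=1$. We get $\E_0(u_0^k)\ge\psi(\mm(A))-C\sigma$ and $\E_1(u_1^k)\ge\psi(\mm(B))-C\sigma$. By \eqref{eq:apriori},
\[
\E_0(u_0^k)\le\psi(\mm(A))+Z+C\sigma,\qquad\E_1(u_1^k)\le\psi(\mm(B))+Z/\theta+C\sigma .
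\]
Summing \eqref{eq:speed} gives (ii).
\end{proof}

\subsection{Concavity of the profile}

Iterating Proposition \ref{prop:step} replaces a set by a smaller and a larger one, with almost no increase of the average perimeter.

\begin{proposition}\label{prop:split}
Let $\ms$ be a $\CD(0,\infty)$ space. Let $\Omega$ have finite perimeter, and let $0<v_0<v=\mm(\Omega)<v_1<\mm(X)$. Put $\theta:=(v-v_0)/(v_1-v)$. Choose $R$ with $\mm(\Omega\setminus B_R(x_0))<v_0$ and $\mm(B_R(x_0))>v_1$. For every $\eta>0$ there are $r\in(0,3R)$ and sets $A,B$ with $A^r\subset B$ such that:
\begin{itemize}
\item[(a)] $\mm(A\setminus\Omega)$, $\mm(\Omega\setminus B)$, $|\mm(A)-v_0|$ and $|\mm(B)-v_1|$ are less than $\eta$;
\item[(b)] $\Per(A)+\theta\Per(B)\le(1+\theta)\Per(\Omega)+\eta$;
\item[(c)] with $Z_*:=(1+\theta)(\Per(\Omega)-hv)+\eta$,
\[
r+\eta\ge\max\Big\{\int_{v_0}^v\frac{\d w}{hw+Z_*},\ \int_v^{v_1}\frac{\d w}{hw+Z_*/\theta}\Big\}.
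\]
\end{itemize}
\end{proposition}

\begin{proof}
Start from an $\eta'$-pair for $\Omega$, with separation $r_-=t'-t$. Apply Proposition \ref{prop:step} repeatedly, with $K=0$, $N=\infty$, $\psi(w)=hw$, $r_+=3R$ and $\Lambda=(2+\theta+1/\theta)(\Per(\Omega)+1)$. Stop as soon as $\mm(B)\ge v_1$. We choose $\eta'$ small, and then $\sigma$ small. Over at most $3R/\sigma$ steps, the errors $C\sigma^2$ have an arbitrarily small sum.

By (i) and (iii), up to arbitrarily small errors, $A$ decreases, $B$ increases, $\mm(A)+\theta\mm(B)$ stays equal to $(1+\theta)v$, and $\Per(A)+\theta\Per(B)$ does not increase. In particular the hypotheses of Proposition \ref{prop:step} persist, and $Z\le Z_*$ at every step.

Until we stop, $A$ meets $B_R(x_0)$. Hence $r\ge2R$ implies $B\supset B_R(x_0)$, and we stop at some $r\le2R+\sigma$. Each step changes the volumes by at most $C\sigma$, so (a) and (b) hold.

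By (ii), the integral of $1/(hw+Z_*)$ between consecutive values of $\mm(A)$ is at most $\sigma+O(\sigma^2)$. The same holds for $1/(hw+Z_*/\theta)$ and $\mm(B)$. Summing gives (c).
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:conc}]
{\bf Step 1.} Lower semicontinuity.

Fix $0<v_-<v<v_+<\mm(X)$. Let $\Omega$ have finite perimeter and volume $v'\ne v$ close to $v$. If $v'<v$, apply Proposition \ref{prop:split} with $(v_0,v_1)=(v_-,v)$ and put $\Omega':=B$. Here $1/\theta\le C|v-v'|$, with $C$ depending only on $v$ and $v_\pm$. If $v'>v$, apply it with $(v_0,v_1)=(v,v_+)$ and put $\Omega':=A$. Here $\theta\le C|v-v'|$. In both cases, for small $\eta$,
\begin{gather*}
|\mm(\Omega')-v|\le\tfrac12|v'-v|,\qquad\mm(\Omega\triangle\Omega')\le2|v'-v|,\\
1+\Per(\Omega')\le(1+C|v'-v|)(1+\Per(\Omega)).
\end{gather*}
Repeat this, stopping if the volume equals $v$. The sets converge in $L^1$ to a set of volume $v$. Hence $1+I(v)\le e^{2C|v'-v|}(1+I(v'))$, and $I$ is lower semicontinuous.

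\medskip
{\bf Step 2.} Concavity.

Let $\eta\to0$ in Proposition \ref{prop:split}(b), use Step 1, and take the infimum over $\Omega$. We obtain
\[
I(v_0)+\theta I(v_1)\le(1+\theta)I(v),\qquad v=\frac{v_0+\theta v_1}{1+\theta}.
\]
So $I$ is concave. Almost every ball centred at $x_0$ has finite Minkowski content. Thus $I$ is finite at some point, and the inequality shows that it is finite everywhere.

Suppose that $\mm(X)=\infty$. Then $I(v)/v$ is non-increasing, and its infimum is $h$ because \eqref{eq:han} is sharp. A non-negative concave function $g$ on $(0,\infty)$ is non-decreasing and satisfies $g(w)\ge g(v)\min\{1,w/v\}$. Taking $g(v)=I(v)-hv$ gives \eqref{eq:main}.

\medskip
{\bf Step 3.} Sharpness.

We use Bobkov's one-dimensional construction \cite{Bob}. Let $J>0$ be concave on $(0,\infty)$, and put $x(v):=\int_1^v\d w/J(w)$. The range of $x$ is an interval unbounded above. Give its closure the density $f$ defined by $f(x(v))=J(v)$.

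Since $(\ln f)'(x(v))=J'(v)$, this density is log-concave and non-decreasing. So the space is $\CD(0,\infty)$. The half line ending at $x(v)$ has volume $v$ and perimeter $J(v)$. Any set of volume $v$ and finite perimeter has an essential boundary point in $[x(v),\infty)$, so its perimeter is at least $J(v)$.
\end{proof}

\begin{remark}\label{rk:pos}
In a $\CD(0,\infty)$ space of finite measure, $I>0$. Indeed, $h=0$ and $R$ can be chosen independently of $\Omega$. Proposition \ref{prop:split}(c) then gives $3R(1+\theta)I(v)\ge v-v_0$.
\end{remark}

\subsection{The differential inequality}

\begin{proof}[Proof of Theorem \ref{th:ode}]
Put $P:=\psi(v)$, $\lambda:=\psi'(v)$ and $\kappa:=\lambda/(N-1)$. Suppose for a contradiction that
\[
2c:=P\psi''(v)+K+\kappa\lambda>0 .
\]
Replace $\psi$ near $v$ by a quadratic polynomial with slightly smaller second derivative, and multiply by a cut-off. We may thus assume that $\psi$ is smooth, is compactly supported in $(0,\mm(X))$, and satisfies $0\le\psi\le I$.

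\medskip
{\bf Step 1.} Choice of weights.

For small $r$ put $j(r):=1+\kappa r$ and $\nu(r):=1+\kappa r+(c-K/2)r^2/N$. If $N<\infty$, then \eqref{eq:ab} gives
\[
\alpha+j-\nu\beta=-\lambda r-cr^2+O(r^3),\qquad
\nu(\alpha+1/j)-\beta=\lambda r+(c-K)r^2+O(r^3).
\]
So Proposition \ref{prop:step}(iv), with $j=j(r)$, implies
\begin{equation}\label{eq:comb}
\Delta_A+\nu\theta\Delta_B\le-(\lambda+cr)a+\big(\lambda+(c-K)r\big)\theta b+O(r^2)(a+\theta b)+C\sigma^2 .
\end{equation}
If $N=\infty$, then $\nu=1$ and \eqref{eq:comb} follows from (iii).

\medskip
{\bf Step 2.} Iteration.

Let $R$ be small, and take $\theta=r_+=R$ and $\Lambda=2P$. Start from an $R^4$-pair for a set of volume $v$ and perimeter less than $P+R^4$. Its separation is some $r_-<R^4$. Apply Proposition \ref{prop:step} with $j=j(r)$ at $r=r_-,r_-+\sigma,\dots$, until the separation reaches $R$. We choose $\sigma$ last, dividing $R-r_-$, and so small that all errors $C\sigma^2$ add up to at most $R^4$. Constants in $O(\cdot)$ are now independent of $R$ and $\sigma$.

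Consider the non-negative quantity
\[
H:=\mathcal D(A)+\nu(r)\theta\,\mathcal D(B).
\]
Initially $H=O(R^4)$. Assume inductively that $H\le R^2$ up to the current stage. Then $Z/\theta\le2R$. By (ii), the volumes are $v+O(R)$, and hence the perimeters are $P+O(R)$. So the next step can be performed.

In the sums below we include this next step. Using (ii) again gives $\sum b\le Pr+O(R^2)$. We claim that $\sum a=O(R^2)$. For $N=\infty$ this follows from $a=\theta b$. For $N<\infty$, the second inequality in (iv) gives
\[
a\le(N+2)\theta b-\theta r\Delta_B+C\sigma^2 .
\]
Summation by parts gives $-\sum r\Delta_B\le\Lambda R$, and the claim follows.

On the other hand, $A^r\subset B$ and \eqref{eq:growth} give $\mm(B)\ge\mm(A)+Pr-O(R^2)$. Altogether,
\begin{equation}\label{eq:vols}
\mm(A)=v+O(R^2),\qquad\mm(B)=v+Pr+O(R^2).
\end{equation}

\medskip
{\bf Step 3.} The contradiction.

By \eqref{eq:vols},
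\[
\psi'(\mm(A))=\lambda+O(R^2),\qquad\nu\,\psi'(\mm(B))=\lambda+(2c-K)r+O(R^2).
\]
Combine these with \eqref{eq:comb} and Taylor's formula for $\psi$. Since $\nu(r+\sigma)\le(1+C_0\sigma)\nu(r)$ with $C_0$ independent of $R$ and $\sigma$, the next value $H'$ satisfies
\[
H'\le(1+C_0\sigma)\Big(H+\big(-cr+O(R^2)\big)(a+\theta b)+C\sigma^2\Big).
\]
All products of the factors $1+C_0\sigma$ lie in $[1,2]$, and $\sum(a+\theta b)=O(R^2)$. Therefore
\[
H'\le O(R^4)-c\,\theta\sum rb .
\]
This closes the induction. At the end, \eqref{eq:vols} shows that the steps with $r\ge R/2$ contribute at least $PR^2/4-O(R^3)$ to $\sum rb$. Thus $0\le H\le-cPR^3/4+O(R^4)$, which is impossible for small $R$.

Finally, suppose that $I(v)=0$. This cannot happen if $K>0$, by Remark \ref{rk:pos}, because $\mm$ is then finite \cite{S1}. If $K=0$, concavity gives $I\equiv0$, so $\psi'(v)=0$ and \eqref{eq:ode} holds. If $K<0$ and $N=\infty$, then \eqref{eq:ode} is trivial.
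\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:lg}]
By Theorem \ref{th:conc} and Remark \ref{rk:pos}, $I$ is positive and continuous on $(0,1)$. The function $I_{K,N}$ satisfies \eqref{eq:ode} with equality and vanishes at $0$ and $1$. For small $\eta>0$,
\[
J(v):=(1-2\eta)\,I_{K,N}\Big(\frac{v-\eta}{1-2\eta}\Big)
\]
solves the same equation on $(\eta,1-\eta)$ and vanishes at the endpoints. Hence $I/J$ attains a minimum $t>0$ on this interval. Theorem \ref{th:ode} with $\psi=tJ$ gives $t^2K\ge K$. Thus $I\ge J$, and we let $\eta\to0$.
\end{proof}

\section{Rigidity}\label{sect:rigid}

In this section $\ms$ is a $\CD(0,\infty)$ space with $h>0$, so $\mm(X)=\infty$. We fix $\Omega$ with $0<v:=\mm(\Omega)<\infty$.

\subsection{Almost extremal sets}

By \eqref{eq:growth}, the neighbourhoods of any set grow at least exponentially with rate $h$. After the removal of a small part, an almost extremal set almost attains this bound. The constants are universal.

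\begin{proposition}[Stability]\label{prop:stab}
Suppose that $\Per(\Omega)\le(1+\delta)hv$ with $0<\delta\le1$. For every $s>0$ there is $E\subset\Omega$ with
\[
\mm(\Omega\setminus E)\le3\sqrt\delta\,e^{hs}v,\qquad\mm(E^s)\le(1+3\sqrt\delta)\,e^{hs}v .
\]
\end{proposition}

\begin{proof}
Put $v_1:=(1+2\sqrt\delta)e^{hs}v$ and $v_0:=v-\sqrt\delta(v_1-v)$. Then $v-v_0<3\sqrt\delta e^{hs}v$. If $v_0\le0$, take $E=\emptyset$. Otherwise apply Proposition \ref{prop:split}, in which $\theta=\sqrt\delta$. As $\eta\to0$, the limit of the second integral in (c) is at least
\[
\frac1h\ln\frac{v_1+(\sqrt\delta+\delta)v}{(1+\sqrt\delta+\delta)v}>s .
\]
So $r>s$ for small $\eta$. By (a), the set $E:=A\cap\Omega$ has the required properties.
\end{proof}

\subsection{Rigidity for CD spaces}

We first show that the signed distance from an extremal set has an exactly exponential distribution. We then couple its sublevel sets to produce the lines.

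\begin{proof}[Proof of Theorem \ref{th:rigid}]
Clearly (iii) implies (ii). If (ii) holds, then $\{\phi<0\}^t\subset\{\phi<t\}$ gives $\mm^+(\{\phi<0\})\le hv$, and (i) follows from \eqref{eq:han}.

\medskip
{\bf Step 1.} (i) implies (ii).

Let $S$ and $S'$ be the supports of the restrictions of $\mm$ to $\Omega$ and to $X\setminus\Omega$. These closed sets cover $X$, so every curve from $S$ to $S'$ meets $S\cap S'$. Since $X$ is a length space, the function
\[
\phi:=\d(\cdot,S)-\d(\cdot,S')
\]
is $1$-Lipschitz. For $s>0$ we have $\{\phi<s\}=S^s$ and $\{\phi\le-s\}=\{\d(\cdot,S')\ge s\}$. Up to null sets, $\{\phi<0\}\subset\Omega\subset S$.

Proposition \ref{prop:stab} gives sets $E_k\subset\Omega$ with $\mm(\Omega\setminus E_k)\to0$ and $\limsup_k\mm(E_k^s)\le e^{hs}v$. If $x\in S^s$, then $\mm(B_s(x)\cap\Omega)>0$, so $x\in E_k^s$ for large $k$. By Fatou's lemma, $\mm(S^s)\le e^{hs}v$. Equality follows from \eqref{eq:growth}.

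Next apply Proposition \ref{prop:split} with $v_0=e^{-hs}v$, letting $v_1\downarrow v$ and $\eta\to0$. We obtain $A_k^{r_k}\subset B_k$ with
\[
\mm(B_k\triangle\Omega)\to0,\qquad\mm(A_k\cap\Omega)\to e^{-hs}v,\qquad\liminf_kr_k\ge s .
\]
If $\d(x,S')<s'<s$, then $\mm(B_{s'}(x)\setminus\Omega)>0$. For large $k$ this ball is therefore not contained in $B_k$, and so $x\notin A_k$. Dominated convergence on $\Omega$ gives $\mm(\{\phi\le-s\})\ge e^{-hs}v$. The reverse inequality follows from \eqref{eq:growth}, because $\{\phi\le-s\}^s\subset\{\phi<0\}$. As $s>0$ is arbitrary, (ii) follows.

\medskip
{\bf Step 2.} (ii) implies (iii).

Let $\lambda_t$ be the normalized restriction of $\mm$ to $\{\phi<t\}$. For $s<t$ and a closed set $F$, apply \eqref{eq:growth} to $F\cap\{\phi<s\}$. This gives $\lambda_s(F)\le\lambda_t(F^{t-s})$. By Strassen's theorem \cite[Theorem 11]{Str}, these inequalities imply that $\lambda_s$ and $\lambda_t$ have a coupling concentrated on $\{\d\le t-s\}$.

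Glue such couplings along the grid $2^{-n}\mathbb Z$, and let $n\to\infty$. The one-time marginals are fixed, so the joint laws at dyadic times converge along a subsequence. By completeness we obtain a probability measure $Q$ on $1$-Lipschitz curves $\xi:\R\to X$ whose time-$t$ marginal is $\lambda_t$. This holds first for dyadic $t$, and then for all $t$ by continuity.

We have $\int\phi\,\d\lambda_t=t-1/h$. Hence, for $Q$-a.e.\ $\xi$, the inequalities
\[
\phi(\xi_t)-\phi(\xi_s)\le\d(\xi_s,\xi_t)\le t-s
\]
are equalities for all $s<t$. With $z:=\phi(\xi_0)<0$, the curve $\gamma_t:=\xi_{t-z}$ is therefore a $\phi$-line. For every Borel $f\ge0$ and every $t$,
\[
\int_{\{t-1<\phi<t\}}f\,\d\mm=ve^{ht}\int_{\{z>-1\}}f(\gamma_{t+z})\,\d Q .
\]
Integrating over $t\in\R$ gives
\[
\int f\,\d\mm=\int_{\{z>-1\}}ve^{-hz}\int_\R f(\gamma_t)e^{ht}\,\d t\,\d Q .
\]
So (iii) holds, with $\qq$ the image of the finite measure $ve^{-hz}\chi_{\{z>-1\}}Q$ under $\xi\mapsto\gamma$.

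\medskip
{\bf Step 3.} The proper non-branching case.

Let $Y$ be the space of $\phi$-lines, with the topology of locally uniform convergence. Define $\Psi:\R\times Y\to X$ by $\Psi(t,\gamma):=\gamma_t$.

If two $\phi$-lines meet, they meet at the same parameter. Following one up to that point and the other afterwards gives another $\phi$-line. By non-branching, the two lines coincide. So the continuous map $\Psi$ is injective. It is proper by the Arzel\`a--Ascoli theorem, and hence is a closed embedding. Its image has full measure by (iii), so it is all of $X$. We conclude by taking $\mm_Y:=\qq$.
\end{proof}

\begin{remark}\label{rk:ex}
Without the Riemannian assumption, the splitting need not be isometric and the extremal sets need not be nested. Let $X=\R\times[0,1]$, with the $\ell^1$ distance and the measure $e^{hx}\d x\,\d y$. Its volume entropy is $h$. It satisfies $\CD(0,\infty)$, being a convex subset of a normed plane with a log-concave density (approximate the norm by smooth, strongly convex ones; see \cite{Ohta09,V}).

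For every $1$-Lipschitz $g:[0,1]\to\R$, the function $\phi(x,y)=x-g(y)$ satisfies (ii). So every set $\{x<g(y)\}$ is extremal. Moreover, $X$ is not an $L^2$-product of $\R$ with another space. Such a product would contain an isometric copy of a Euclidean square, which is impossible in the $\ell^1$ plane by Rademacher's theorem.
\end{remark}

\end{document}
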